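\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cW{{\mathcal W}}
\def\bn{{\mathbf n}}

\begin{document}

\title{Complements of subanalytic Legendrians have no moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a subanalytic family of compact singular Legendrians in any dimension, the parameter space is shown to split into finitely many pieces, over each of which the complements form a locally trivial bundle of contact manifolds. Every compact subanalytic Legendrian is also shown to deform to a Weinstein hypersurface without changing its complement. This answers, for subanalytic stops, a question of Ganatra, Pardon and Shende on the existence of ribbons. Both results follow from an isotopy theorem for smoothly stratified families whose secants satisfy a regularity condition.
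\end{abstract}

\maketitle

\section{Introduction}

Singular Legendrians have become standard objects of symplectic topology. They occur as singular supports of constructible sheaves, as cores of Weinstein hypersurfaces \cite{E2}, and as stops for partially wrapped Fukaya categories \cite{GPS1}, \cite{GPS2}. Two basic tools of the smooth theory are not available for them in general. One is the isotopy extension theorem, by which the complement of a moving Legendrian does not change. The other is the standard neighborhood, or {\em ribbon}, a Liouville hypersurface with the Legendrian as its core. Ganatra, Pardon and Shende raise the question of whether the stops that arise in practice have Weinstein ribbons, possibly after a small deformation \cite[Remarks 1.3 and 1.8]{GPS1}. Shende asks which singular Legendrians have ribbons, and which families come from isotopies of ribbons \cite[Section 3]{Sh}.

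Ribbons of Legendrian graphs in dimension three go back to Giroux \cite{Gi}. On the symplectic side, Weinstein neighborhoods have recently been built for Kodaira fibers \cite{Le} and for conical stratified Lagrangians \cite{Sk}; see also \cite{KTZ}. Nadler \cite{N} deforms Legendrian singularities to arboreal ones while preserving their categories of sheaves. The invariance theorems for families in \cite{Z} and \cite{GPS1} take as their hypotheses an isotopy of convex neighborhoods and a trivialization of the complements, respectively. Here we construct such neighborhoods and trivializations for arbitrary subanalytic singularities, with no local models.

Throughout, $(Y,\alpha)$ is a $(2n+1)$-manifold with a contact form. Both are assumed real analytic whenever subanalytic sets are mentioned.

\begin{de}
A {\em subanalytic Legendrian\/} is a compact subanalytic subset of $Y$ on whose regular part $\alpha$ vanishes. For a bounded subanalytic set $B\subset\R^d$, a {\em subanalytic family\/} over $B$ is a set $\Lambda\subset B\times Y$, subanalytic and relatively compact in $\R^d\times Y$, whose fibers $\Lambda_b$ are subanalytic Legendrians.
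\end{de}

\noindent
We allow pieces of dimension less than $n$. Examples include the union of the unit conormals of a subanalytic Whitney stratification of a closed manifold, and more generally the compact stops of \cite{GPS2}. By Whitney's condition (a), $\alpha$ vanishes on every subanalytic arc in $\Lambda_b$.

\begin{de}
Let $P$ be a manifold, possibly with corners, and let $A\subset P\times Y$ be closed and proper over $P$. The family of fibers $A_p$ is {\em steady\/} if $(P\times Y)-A\to P$ is locally trivial as a smooth bundle of contact manifolds.
\end{de}

Our first result is a contact version of Hardt's triviality theorem \cite{H}.

\begin{thm}\label{hardt}
For any subanalytic family $\Lambda$ over $B$, there is a partition of $B$ into finitely many connected subanalytic submanifolds, over each of which $\Lambda$ is steady.
\end{thm}

\noindent
A partition is needed, since a Legendrian knot can pass through itself. The pairs $(Y,\Lambda_b)$ cannot be trivialized smoothly, since four Legendrian arcs leaving a point of $\R^3$ have a cross-ratio. Nor can the Legendrian hypothesis be dropped: The open sets $\{0<z<\theta\}$ in $(T^3,\cos z\,dx+\sin z\,dy)$ have subanalytic complements, but represent uncountably many contactomorphism types \cite{E1}. We do not claim that our trivializations extend continuously over $\Lambda$.

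\begin{cor}
Fix $n$ and $k$, and consider the subanalytic Legendrians in the standard $S^{2n+1}$ that are Boolean combinations of at most $k$ polynomial inequalities of degree at most $k$. Their complements fall into finitely many contactomorphism types.
\end{cor}

\noindent
Indeed, there are finitely many Boolean formulas to consider, and the coefficients can be scaled into a cube. By the Tarski--Seidenberg theorem, those coefficients that yield Legendrians form a semialgebraic set $B$.

We turn to ribbons. A {\em Liouville hypersurface\/} is a compact hypersurface $F\subset Y$ for which $(F,\alpha|F)$ is a Liouville domain. It is {\em Weinstein\/} if its Liouville field is gradient-like for a Morse function with $\partial F$ as a regular level set. A subanalytic Legendrian need not be the core of such a hypersurface. For example, lift to $\R^3$ the four short arcs that leave $0\in\R^2$ along the positive axes and along $y=x^2$ and $x=y^2$ in the first quadrant. A smooth surface containing the Legendrian lift would be a graph near $0$. It would give a primitive of the area form vanishing on all four arcs, and there is none \cite[Remark 1.2]{E2}. Thus some deformation is necessary. The next theorem provides one that is invisible to the complement.

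\begin{thm}\label{ribbon}
Let $O$ be a neighborhood of a subanalytic Legendrian $\Lambda\subset Y$. There is a steady family $F_t\subset O$, $0\le t\le1$, such that:
\begin{itemize}
\item[a)] $F_0=\Lambda$, and the sets $F_t$, $t>0$, form a smooth isotopy of Liouville hypersurfaces.
\item[b)] $F_1$ is Weinstein, with critical points of index at most $\dim\Lambda$.
\item[c)] For $t>0$, short Reeb segments carry $\Lambda$ homeomorphically onto a deformation retract of $F_t$.
\end{itemize}
\end{thm}

\noindent
Over each piece in Theorem~\ref{hardt}, the hypersurfaces can locally be chosen to depend smoothly on $b$ (Theorem~\ref{main}). In this sense, the family comes from an isotopy of ribbons there.

Now suppose that $Y$ is the boundary at infinity of a Liouville manifold $X$. By \cite[Theorem 1.4]{GPS1}, a steady family over $[0,1]$ induces a quasi-equivalence $\cW(X,A_0)\simeq\cW(X,A_1)$ of partially wrapped Fukaya categories. We conclude:

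\begin{cor}
For every subanalytic Legendrian $\Lambda\subset Y$ there is a Weinstein hypersurface $F\subset Y$ with $\cW(X,\Lambda)\simeq\cW(X,F)$. In a subanalytic family, the quasi-equivalence type of $\cW(X,\Lambda_b)$ is constant on each piece given by Theorem~\ref{hardt}.\qed
\end{cor}

Analyticity will be used only to find good stratifications. In Section~2 we isolate the required properties, show that subanalytic families have them generically, and state an isotopy theorem in the smooth category (Theorem~\ref{main}). Section~3 contains its proof and derives Theorems~\ref{hardt} and \ref{ribbon}. The hypersurfaces are built one stratum at a time, by an ambient form of Weinstein's handle attachment \cite{W}, \cite{CE}. A stratum can be attached when the chords of the boundary already constructed have positive action. The main work is to preserve this property, uniformly in the parameter.

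\section{Smooth stratifications}

Identify $\R^{2n}$ with $\C^n$, with complex structure $J$ and symplectic form $\omega(v,w)=\langle Jv,w\rangle$. A {\em Darboux chart\/} identifies an open set of $Y$ with a convex open set in $\R^{2n}\times\R$, so that $\alpha=dz+\frac12\omega(x,dx)$. For points $x,y$ in such a chart, $y-x$ will denote the difference of their {\em horizontal\/} (that is, $\R^{2n}$) components. We similarly identify vectors in $\ker\alpha$ with their horizontal components. Let
$$a(x,y)=z(y)-z(x)+\tfrac12\omega(x,y)$$
be the integral of $\alpha$ along the segment from $x$ to $y$. If $x$ and $y$ move along arcs tangent to $\ker\alpha$, differentiation gives
\begin{equation}\label{var}
a(x,y)'=\tfrac12\omega(x'+y',y-x).
\end{equation}

Let $B$ be a manifold. Suppose $S\subset B\times Y$ is a submanifold that submerses to $B$, whose fibers $S_b$ lie in the chart and are tangent to $\ker\alpha$. Horizontal projection immerses each $S_b$. For $(b,x)$ close to a given point of $S$, there is then a unique nearby point $\pi x\in S_b$ for which $\bn=x-\pi x$ is orthogonal to $S_b$. We write $r=|\bn|$.

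\begin{de}\label{regular}
Let $\Lambda\subset B\times Y$ be closed and proper over $B$. Suppose it is a disjoint union of smooth submanifolds $S_1,\dots,S_m$ satisfying Whitney's conditions, with each $S_1\cup\dots\cup S_j$ closed. Suppose each stratum $S$ submerses to $B$ with fibers tangent to $\ker\alpha$, and the closure of its image in $Y$ lies in a chosen Darboux chart. We call $\Lambda$ a {\em regular family\/} if the following hold in that chart at each $p\in S$. Here $x,y$ are points of a common fiber $\Lambda_b$, with $(b,x)$ and $(b,y)$ near $p$.
\begin{itemize}
\item[(R0)] If $x\ne y$ then $y-x\ne0$.
\item[(R1)] There is a constant $C$ such that
$$|\omega(w,y-x)|\le C\,(|x-q|+|y-q|)\,|y-x|$$
for all $(b,q)\in S$ near $p$ and all unit vectors $w\in T_qS_b$.
\item[(R2)] $a(\pi x,x)=o(r^2)$ as $(b,x)\to p$.
\item[(R3)] Let $(b_i,x_i)$ and $(b_i,y_i)$ tend to $p$, and let $\bn_i,r_i$ be the values of $\bn,r$ at $x_i$. If $0<|y_i-x_i|=o(r_i)$, $\bn_i/r_i\to\nu$ and $(y_i-x_i)/|y_i-x_i|\to J\nu$, then
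$$\liminf\frac{a(x_i,y_i)}{r_i\,|y_i-x_i|}>0.$$
\end{itemize}
\end{de}

\noindent
Condition (R0) excludes short Reeb chords, like the gap condition of Nadler and Shende \cite{NS}. Condition (R1) is in the spirit of Verdier's condition \cite{V}. It implies that limits of secants of $\Lambda_b$ are $\omega$-orthogonal to the stratum. The last two conditions will control the actions of chords on thin tubes around $S_b$.

\begin{lem}\label{generic}
Let $\Lambda$ be a subanalytic family over an analytic submanifold $B\subset\R^d$. Then $\Lambda$ is regular over the complement of a closed subanalytic subset of $B$ of smaller dimension.
\end{lem}

\begin{proof}
We use the standard properties of bounded subanalytic sets, as collected in \cite{DM}: stratification, generic validity of Whitney's conditions, subanalytic choice, curve selection, Hardt triviality and Puiseux expansions. In particular, a bounded subanalytic arc $g(\tau)$ in a Euclidean space satisfies
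\begin{equation}\label{puiseux}
|g'|\le C|g|/\tau\quad\text{for small }\tau>0.
\end{equation}
We also need the following principle. If $E\subset S\times\R^N$ is bounded and subanalytic, then the fiber of the closure of $E$ over $p$ is the closure of the fiber $E_p$, for all $p$ outside a subanalytic subset of $S$ of smaller dimension. (Apply Hardt triviality to the pair consisting of $E$ and its closure.) Thus, at a generic $p$, any limit attained by a sequence in $E$ is attained along an arc in $E_p$. We will include ratios among the coordinates of $E$, compactifying $\R$ to an interval.

Let $S\subset\Lambda$ be a subanalytic, analytic submanifold that submerses to $B$ and lies over a compact subset of an analytic Darboux chart. We claim that (R0)--(R3) hold at generic points of $S$.

For (R0), the principle reduces us to arcs $x\ne y$ in a fixed $\Lambda_b$, tending to the same point, with $y-x=0$. Then $a(x,y)$ vanishes by \eqref{var}. But it equals $z(y)-z(x)\neq0$, so there are no such arcs.

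For (R2) and (R3), take $E$ to consist of the points $(b,q)\in S$, together with $x,y\in\Lambda_b$ for which $x-q$ is nonzero and orthogonal to $T_qS_b$, and the ratios that occur in the condition. We are reduced to arcs with $b$ and $q=\pi x$ fixed. Parametrize by $r$, so that $x-q=r\nu+o(r)$ and $x'\to\nu$. By \eqref{var}, $a(q,x)'=o(r)$, which gives (R2). In the setting of (R3), we have $y-x=cr^k(J\nu+o(1))$ with $c>0$ and $k>1$. Then $y'\to\nu$, so $a(x,y)'=cr^k(1+o(1))$. The ratio in (R3) therefore tends to $1/(k+1)>0$.

For (R1), write $\Delta=|x-q|+|y-q|$. We first observe that for fixed $(b,q)$,
\begin{equation}\label{small}
|a(x,y)|\le\Delta\,|y-x|\quad\text{for all }x,y\in\Lambda_b\text{ near }q.
\end{equation}
By curve selection it suffices to check this along arcs tending to $q$. For small values of the parameter, $|y-x|$ is nondecreasing and $\frac12|x'+y'|\le\Delta'$. Hence \eqref{small} follows by integrating \eqref{var}.

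Now project the standard basis of $\R^{2n}$ orthogonally to the spaces $T_qS_b$, obtaining $2n$ analytic vector fields on $S$. If (R1) fails on a set of full dimension, then for one of these fields $e$, the ratio
$$Q=|\omega(e(q),y-x)|\big/\bigl(\Delta\,|y-x|\bigr)$$
is unbounded near each point of an open subset of $S$. After shrinking this subset, the principle makes $Q$ unbounded as $x,y\to q$ with $(b,q)$ fixed. Let $q(\tau)\in S_b$ be an integral curve of $e$ in the subset. Choose subanalytic arcs $x(\tau),y(\tau)\in\Lambda_b$ satisfying \eqref{small} and $Q\ge\tau^{-2}$. Since $q'=e(q)$, equation \eqref{var} reads
$$\omega(e(q),y-x)=a(x,y)'-\tfrac12\omega\bigl((x-q)'+(y-q)',y-x\bigr).$$
By \eqref{puiseux} and \eqref{small} we obtain $Q\le C/\tau$, a contradiction. This proves the claim.

Finally we stratify. By the principle, we can remove a closed subset of $B$ of smaller dimension so that $\Lambda$ becomes closed and proper over $B$. Cover its image in $Y$ by finitely many balls, each relatively compact in an analytic Darboux chart. Given a closed subanalytic $\Lambda^k\subset\Lambda$ of dimension at most $k$, choose a closed subanalytic $\Lambda^{k-1}\subset\Lambda^k$ of dimension less than $k$ with the following properties. The difference is an analytic $k$-manifold. Each of its components lies over one of the balls, has constant rank over $B$, and satisfies Whitney's conditions with the strata already chosen. Those components that submerse to $B$ satisfy (R0)--(R3). Starting from $\Lambda$ and descending, we obtain finitely many strata, which we list by increasing dimension. It remains to remove from $B$ the closures of the images of the strata that do not submerse.
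\end{proof}

\begin{thm}\label{main}
Let $\Lambda$ be a regular family over $B$. Fix $b_0\in B$ and a neighborhood $O$ of $\Lambda_{b_0}$. Then there are a closed ball $P$ about $b_0$ and a smooth family of Liouville hypersurfaces $F_{b,t}\subset O$, for $b\in P$ and $0<t\le1$, such that:
\begin{itemize}
\item[a)] With $F_{b,0}=\Lambda_b$, the family is steady over $P\times[0,1]$. In particular, $\Lambda$ is steady over $B$.
\item[b)] Each $F_{b,t}$, $t>0$, is isotopic through Liouville hypersurfaces to a Weinstein hypersurface with critical points of index at most $\dim\Lambda_b$. The hypersurface $F_{b_0,1}$ is itself of this kind.
\end{itemize}
\end{thm}

\section{Proofs}

The proof of Theorem~\ref{main} has two ingredients. One turns a supply of convex neighborhoods into a trivialization, and the other produces the neighborhoods. The first is a parametric form of the familiar fact that a convex hypersurface has an infinitely long invariant collar (cf.\ \cite[Section 2]{E2}).

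\begin{lem}\label{convex}
Let $P$ be a ball, or the product of a ball and an interval, and let $A\subset P\times Y$ be compact. Suppose $A$ has arbitrarily small neighborhoods $N$ whose fibers form a smooth family of compact domains, with a smooth family of contact vector fields transverse to their boundaries. Then $A$ is steady.
\end{lem}

\begin{proof}
Choose such neighborhoods $N^1\supset N^2\supset\cdots$ with intersection $A$ and with disjoint fiberwise boundaries $\Sigma^j$. The given vector fields $v$ define disjoint collars of the $\Sigma^j$ that miss $A$. After rescaling, each collar has a coordinate $s\in[-1,1]$ with $v=\partial_s$. Multiply the Hamiltonian of $v$ by a function $\chi(s)\ge0$ that is positive exactly on $(-1,1)$. The new contact field differs from $\chi v$ by a field tangent to the characteristic foliations of the levels of $s$. Its flow therefore identifies the open collar with $\Sigma^j\times\R$, and the fiberwise contact structure becomes $\R$-invariant.

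By Gray's argument, any connection on a family of contact manifolds has a unique correction, with values in the contact planes, whose parallel transport preserves these planes. The correction is local and natural. An $\R$-invariant connection on $\Sigma^j\times\R\to P$ thus has an $\R$-invariant correction. Its transport along a segment of $P$ changes the $\R$-coordinate by less than some $T_j$. Choose a connection on $(P\times Y)-A$ that agrees with the invariant one near $\Sigma^j\times[-T_j,T_j]$ for each $j$, and with the product connection outside the collars, and correct it. No horizontal lift of a segment can cross an entire collar, so none can approach $A$. Transport along radial segments is now the required trivialization.
\end{proof}

To state the second ingredient, we pass from a regular family $\Lambda$ to a symplectic manifold. By (R0) and compactness, there is a $\delta>0$ such that the Reeb flow embeds $\Lambda_b\times[-4\delta,4\delta]$ in $O$ for all $b$ near $b_0$. For $b=b_0$, extend the time coordinate continuously to $Y$. Approximate it by a smooth function, and average along the flow over $[-\delta,\delta]$. On $\Lambda_{b_0}\times[-3\delta,3\delta]$, the result is as close as we like to the time coordinate, with Reeb derivative close to $1$. Its zero set thus meets each of these Reeb segments once, transversely and near the midpoint. Let $M$ be a small neighborhood of the intersection points in the zero set. The flow embeds $M\times(-\delta,\delta)$ in $O$, with
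$$\alpha=dz+\lambda_0,\qquad\lambda_0=\alpha|M,$$
and $\omega=d\lambda_0$ is symplectic. For $b$ in a small closed ball $P$, the set $\Lambda_b$ is the graph $z=-f_b$ of a function on a compact set $L_b\subset M$. We extend $f$ continuously from $L\subset P\times M$ to all of $P\times M$, with $|f|<\delta/2$.

The strata project diffeomorphically to strata of $L$, for which we keep the same names. On each of their fibers, $f_b$ is smooth and $df_b=\lambda_0$. The {\em action\/} of a path $\gamma$ in $M$ from $x\in L_b$ to $y\in L_b$ is
$$\cA(\gamma)=\int_\gamma\lambda_0-f_b(y)+f_b(x).$$
This is the integral of $\alpha$ over any lift of $\gamma$ with ends on $\Lambda_b$. We may assume the Reeb segments from each stratum $S$ to $M$ stay in the chart of $S$. Horizontal projection then gives flat symplectic coordinates on $M$ near $S$, in which $a(x,y)$ is the action of a straight segment and (R1)--(R3) hold unchanged. Whitney's conditions pass to the fibers, because the strata submerse to $P$. They survive the projection to $M$, because it is injective on $\ker\alpha$. Thus we have:
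\begin{itemize}
\item[(W)] If points $(b_i,x_i)$ of a stratum $R$ tend to $(b,q)\in S\neq R$, and $T_{x_i}R_{b_i}$ and $\bn_i/r_i$ converge, then the limit space contains $T_qS_b$ and the limit vector.
\end{itemize}

Define Hamiltonian fields by $\omega(X_G,\cdot)=-dG$. If $Z$ is the Liouville field of a primitive $\lambda$ of $\omega$, then $\lambda(X_G)=dG(Z)$. For a compact domain $W=\{G\le s\}$ with $s$ a regular value, a {\em chord\/} is a trajectory of $X_G$ in $\partial W$, of positive duration, with both ends on $L_b$. We call $W$ {\em $(b,\varepsilon)$-good\/} if:
\begin{itemize}
\item[(i)] $\partial W$ is transverse to each stratum of $L_b$;
\item[(ii)] $W$ is a Weinstein domain, with indices at most $\dim L_b$, for a Liouville form $\lambda_0-dh$ with $|h-f_b|<\varepsilon$;
\item[(iii)] every chord has positive action.
\end{itemize}
A {\em gauge\/} for a compact set $K\subset P\times M$ is a continuous function $\varphi\ge0$ that vanishes exactly on $K$, is smooth off $K$, and is constant outside a compact set.

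\begin{prop}\label{gauge}
There is a gauge $\varphi$ for $L$ such that, for all sufficiently small $t>0$ and all $b\in P$, the value $t$ is regular for $\varphi_b$ and $W_{b,t}=\{\varphi_b\le t\}$ is $(b,t)$-good.
\end{prop}

\noindent
We postpone the proof until we have derived the theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $t_1<\delta/10$ so that the proposition applies for $t\le2t_1$. Consider the conditions on $h$ that $|h-f_b|<t$ on $W_{b,t}$, and that the Liouville field of $\lambda_0-dh$ point out of $W_{b,t}$. They are convex in $h$ and open in $(b,t)$. A partition of unity on $P\times(0,2t_1]$ therefore gives a smooth family $h_{b,t}$ satisfying them. We can take $h_{b_0,t_1}$ to be the function in (ii). Let $F_{b,t}$ be the graph $z=-h_{b,t}$ over $W_{b,t}$. The form $\alpha$ restricts to $\lambda_0-dh_{b,t}$, so $F_{b,t}$ is a Liouville hypersurface. Linear interpolation to the functions in (ii) gives (b), once we rescale $[0,t_1]$ to $[0,1]$.

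Set $W_{b,0}=L_b$ and $h_{b,0}=f_b$. The sets $F_{b,t}$, $0\le t\le t_1$, form a compact family $A$. For small $\tau>0$ let
$$\eta=\tau+\sup_{b,t}\ \max_{W_{b,t}}|h_{b,t+\tau}-h_{b,t}|.$$
Then $\eta\to0$ as $\tau\to0$. (Use $|h_{b,t}-f_b|\le t$ for small $t$, and smoothness elsewhere.) Let $Z$ be the Liouville field of $\lambda_0-dh_{b,t+\tau}$. By compactness there is a $\tau'\in(0,\tau)$ such that $d\varphi_b(Z)>0$ wherever $-\tau'\le\varphi_b-t-\tau\le0$. Choose a smooth nondecreasing function $\beta$ that vanishes on $(-\infty,-\tau']$, with $\beta(0)=1$ and $\beta'(0)>0$. In terms of the coordinate $\zeta=z+h_{b,t+\tau}$, define a domain over $W_{b,t+\tau}$ by
$$N_{b,t}=\{\beta(\varphi_b-t-\tau)+\zeta^2/\eta^2\le1\}.$$
It contains $F_{b,t}$ in its interior, and the contact field $Z+\zeta\partial_\zeta$ is transverse to its boundary. These data are smooth in $(b,t)\in P\times[0,t_1]$. As $\tau\to0$ we obtain arbitrarily small neighborhoods of $A$, so Lemma~\ref{convex} gives (a).
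\end{proof}

\begin{proof}[Proof of Theorems~\ref{hardt} and \ref{ribbon}]
For Theorem~\ref{hardt}, partition $B$ into finitely many analytic submanifolds. By Lemma~\ref{generic} and Theorem~\ref{main}, the family is steady over each of these, away from a closed subanalytic subset of smaller dimension. The complement of this subset has finitely many components, and the subset itself is handled by induction on dimension.

When $B$ is a point, Lemma~\ref{generic} removes nothing. Thus Theorem~\ref{main} gives Theorem~\ref{ribbon}(a) and (b). For (c), we must show that $L$ is a deformation retract of $W_t$. Since $L$ is homeomorphic to a polyhedron, it is a retract of a neighborhood. For small $t'$, the restriction of the retraction to $W_{t'}$ is homotopic in $W_t$ to the inclusion, rel $L$. But $W_t$ deformation retracts onto $W_{t'}$, since $\varphi$ has no critical values in $[t',t]$.
\end{proof}

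\begin{proof}[Proof of Proposition~\ref{gauge}]
We construct such a gauge for each $S_1\cup\dots\cup S_j$ by induction, where (i)--(iii) always refer to all of $L$. For the empty set take $\varphi=1$. Suppose then that $\varphi$ has been found for $K=S_1\cup\dots\cup S_{j-1}$, and let $S=S_j$. Choose a smooth $\rho\ge0$ on $(P\times M)-K$ that vanishes exactly on $S$, equals $r^2$ near $S$, and equals $1$ outside a compact set. Dropping the subscript $b$, we set
$$G=(\varphi-t)\rho,\qquad W'=K\cup\{G\le s\}.$$
Thus $W'$ is $W_{b,t}$ slightly thickened, together with a thin tube around $S$.

Fix any $b_0\in P$ and any sufficiently small $t_0>0$. We claim that for $(b,t,s)$ near $(b_0,t_0,0)$ with $s>0$, the value $s$ is regular and $W'$ is $(b,2t_0)$-good. Given the claim, compactness of $P$ provides a smooth function $\sigma>0$ on $(0,\infty)$, with $\sigma'>0$ and $\sigma(0+)=0$, for which $s=\sigma(t)$ is regular and makes $W'$ $(b,3t)$-good for all $b$ and all small $t$. Off $K\cup S$, the equation
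$$(\varphi-\tilde\varphi)\rho=\sigma(\tilde\varphi)$$
defines a smooth function $\tilde\varphi$ with $0<\tilde\varphi<\varphi$. It extends continuously by $0$ over $K\cup S$, and its sublevel sets are the domains $W'$. Then $3\tilde\varphi$ is the required gauge. We prove the claim in four steps.

\smallskip
\noindent{\em Step 1: A primitive adapted to $S$.}
Near $S$, define $h_S(x)=f(\pi x)+\int_{[\pi x,x]}\lambda_0$ and $\lambda_S=\lambda_0-dh_S$. Varying the segment gives $\lambda_S(\xi)=\frac12\omega(\bn,\xi+d\pi\,\xi)$. We have $X_\rho=2J\bn$, and $d\pi$ is within $O(r)$ of an orthogonal projection. Hence, near any compact subset of $S$,
\begin{equation}\label{model}
|\lambda_S|\le Cr,\qquad\lambda_S(X_\rho)\ge\tfrac12\rho,\qquad h_S-f=a(\pi x,x)\ \text{ on }L.
\end{equation}

Let $V=\partial W_{b_0,t_0}$ and $D=S_{b_0}\cap\{\varphi\ge t_0\}$. By (i), $D$ is a compact manifold with boundary $D\cap V$. Choose a Morse function on $D$ that equals $\varphi$ near $\partial D$. Extend it to a smooth family of functions $\psi$ near $V\cup D$, for $b$ near $b_0$, with $\psi=\varphi$ near $V$ and $\psi=\psi\circ\pi$ near the critical points. Let $w$ be the gradient of $\psi|S_b$, and set
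$$g(x)=\omega(w(\pi x),\bn).$$
Then $|g|\le Cr$, and by (R1) we have $|g|\le C\rho$ on $L$. Along $S_b$, $dg=\omega(w,\cdot)$. In particular $dg(X_\varphi)=d\varphi(w)>0$ on $\partial D$. For $b=b_0$, the flow of $X_\varphi$ therefore embeds $\Gamma\times I$ in $M$, where $\Gamma$ is a neighborhood of $\partial D$ in $\{g=0\}$ and $I$ is an interval about $0$. We now use the positivity of actions, by way of a lemma that is proved last.

\begin{lem}\label{extend}
Let $X$ be a vector field on a closed manifold $V$, let $\ell>0$ be a smooth function, and let $e:Q\to(-\varepsilon,\varepsilon)$ be continuous on a compact set $Q\subset V$. Suppose the trajectories of positive duration with both ends on $Q$ have durations bounded away from $0$, and that each one, running from $x$ to $y$, satisfies $\int\ell>e(y)-e(x)$. Then there is a $\theta<1$ such that $e$ is a uniform limit on $Q$ of smooth functions $k:V\to(-\varepsilon,\varepsilon)$ with $dk(X)\le\theta\ell$.
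\end{lem}

\noindent
Let $h_W$ be the function given by (ii) for $W_{b_0,t_0}$. Apply the lemma with $X=X_\varphi$, $\ell=(\lambda_0-dh_W)(X)$, $Q=\partial D$, $e=f-h_W$ and $\varepsilon=t_0$. The flow box excludes short trajectories, and the inequality is (iii). Extend $h_W+k$ to a neighborhood of $V$. The resulting function $h'$ is as close as we like to $h_S$ on $\partial D$, while $(\lambda_0-dh')(X)\ge(1-\theta)\ell$ on $V$. Cut off $(h_S-h')|\Gamma$ outside a small neighborhood of $\partial D$, so that it is uniformly small. Multiply it by a fixed bump function on $I$, equal to $1$ at $0$, and add the product to $h'$. This changes $h'$ and $dh'(X)$ arbitrarily little. We obtain a function $h$ such that $|h-f|<2t_0$ and $\lambda_1=\lambda_0-dh$ is positive on $X_\varphi$ near $V$. Moreover $h=h_S$ on $\Gamma$ near $\partial D$, so
\begin{equation}\label{kappa}
h=h_S-\kappa g
\end{equation}
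near $\partial D$ for a smooth function $\kappa$. Along $S$ the Liouville field of $\lambda_1$ is $\kappa w$, so $\kappa>0$ on $\partial D$. Extend $\kappa$ to a positive function near $D$, and use \eqref{kappa} to extend $h$ over a neighborhood of $V\cup D$. Using a fixed cutoff, extend $h$ to a smooth family for $b$ near $b_0$, so that \eqref{kappa} continues to hold near $D$. From now on, all estimates are uniform for $b$ near $b_0$.

\smallskip
\noindent{\em Step 2: Splicing.}
Let $u=\varphi-t_0$. The Liouville field of $\lambda_1$ is tangent to $S$. Thus there are constants $c,C>0$ such that, near $V\cup D$,
$$\lambda_1(X_\varphi)\ge c-C|u|,\qquad|\lambda_1(X_\rho)|\le C\rho.$$
Let $\chi(u)\in(0,1]$ be a function that equals $1$ near $(-\infty,0]$. Set $H=h$ near $V$ and $H=h_S-\chi(u)\kappa g$ near $D$, and let $\lambda=\lambda_0-dH$. Near $D$,
$$\lambda=(1-\chi)\lambda_S+\chi\lambda_1+\kappa g\chi'\,d\varphi.$$
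The last term vanishes on $X_\varphi$, and is $O(|\chi'|\rho)$ on $X_\rho$. Since $X_G=\rho X_\varphi+(\varphi-t)X_\rho$, we find that for $t=t_0$ and $u\ge0$,
$$\lambda(X_G)/\rho\ \ge\ c\chi+\tfrac12u-Cu(\chi+|\chi'|)-Cr,$$
with a new constant $C$ that is independent of $\chi$. Choose a smooth, positive, nonincreasing function $\beta$ that equals $1$ on $(-\infty,1]$ and tends to $0$ so slowly that $C|v\beta'(v)|\le\frac c4\beta(v)$. Take $\chi(u)=\beta(u/\varepsilon)$. Then $Cu|\chi'|\le\frac c4\chi$. The term $Cu\chi$ is at most $\frac c4\chi$ for $u\le c/4C$, and at most $\frac14u$ for larger $u$ if $\varepsilon$ is small. The right side above is then at least $\frac c2\chi+\frac14u-Cr$, which is bounded below by a positive constant for small $r$.

Near $V$, positivity of $\lambda(X_G)/\rho$ follows directly from the estimates for $\lambda_1$. Since $\lambda(X_\rho)/\rho$ is bounded, we can also vary $t$ slightly. We conclude that on a small compact neighborhood $U$ of $V\cup D$, for $(b,t)$ near $(b_0,t_0)$ and new constants $c,C>0$,
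\begin{equation}\label{key}
\lambda(X_G)\ge c\rho\ \text{ where }\varphi\ge t,\qquad|f-H|\le C\rho\ \text{ on }L.
\end{equation}
The second estimate comes from \eqref{model}, (R2) and the bound for $g$ on $L$. We may also assume $|f-H|<2t_0$ on $U$. For $(b,t,s)$ near $(b_0,t_0,0)$, the cobordism $E=\{\varphi\ge t,\ G\le s\}$ lies in $U$. In particular, $s$ is a regular value.

\smallskip
\noindent{\em Step 3: Conditions} (i) {\em and} (ii).
Suppose (i) fails for a sequence $(b_i,t_i,s_i)\to(b_0,t_0,0)$, at points $x_i$ of a stratum $R$. We may assume $x_i\to q\in V\cup D$. Away from $S$, the boundary of $W'$ is a level of $\varphi-s_i/\rho$, which converges in $C^1$ to $\varphi$. By (W) and (i) for $V$, we must have $q\in D$. Write $u_i=\varphi(x_i)-t_i>0$. On a subsequence, $\bn_i/r_i\to\nu$ and
\begin{equation}\label{limit}
\frac{dG}{r_i(r_i+u_i)}\ \longrightarrow\ \mu\,d\varphi+2(1-\mu)\langle\nu,\cdot\rangle,\qquad\mu=\lim\frac{r_i}{r_i+u_i}.
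\end{equation}
If $\mu>0$ then $q\in V$, and the limit is nonzero on $T_qS_{b_0}$. If $\mu=0$ it is nonzero on $\nu$. Either case contradicts (W).

For (ii), let $Z$ be the Liouville field of $\lambda$. By \eqref{key} it has no zeros on $E-S$, and on $S$ it equals $\chi\kappa w$. Its zeros in $E$ are thus the critical points of $\psi|S_b$. Let $\Delta$ be the distance to this finite set (or $1$ if it is empty). Near a zero we have $d\psi(Z)\ge c'|w|^2-C'|w|r$, and elsewhere on $S\cap E$ we have $d\psi(Z)>0$. Hence $d\psi(Z)\ge c'\Delta^2-C'\rho$ on $E$, after changing the constants $c',C'>0$. Define
$$\Phi=G+\epsilon(s-G)(\psi-t).$$
This equals $0$ and $s$ on the two ends of $E$. For small $\epsilon>0$, \eqref{key} gives
$$d\Phi(Z)\ge\tfrac c4\rho+\epsilon c'(s-G)\Delta^2.$$
Since $G$ vanishes on $S$, the right side is at least a positive multiple of $\Delta^2$. Both $Z$ and $d\Phi$ vanish where $\Delta=0$. It follows that $\Phi$ is Morse and $Z$ is gradient-like for it. The stable manifolds in $E$ lie in $S_b$, because $G\ge0$ increases along $Z$ off $S_b$. This bounds the indices.

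It remains to join $E$ to $W_{b,t}$. The latter has a Liouville form $\lambda_0-dh_0$ and Morse function $\Phi_0$ by (ii). On a thin inner collar, both this form and $\lambda$ are positive on $X_{\Phi_0}$. Interpolate there from $h_0$ to $H$ by a cutoff that is a function of $\Phi_0$. The differential of the cutoff vanishes on $X_{\Phi_0}$, so positivity is preserved, as is the bound $2t_0$. After adding a constant, $\Phi_0$ agrees with $\Phi$ on $\partial W_{b,t}$. Both increase along the Liouville field, so we can smooth their union to obtain (ii).

\smallskip
\noindent{\em Step 4: Condition} (iii).
Suppose that for a sequence $(b_i,t_i,s_i)\to(b_0,t_0,0)$ there are chords $\gamma_i$ of $X_G$, running from $x_i$ to $y_i$ in time $T_i$, with $\cA(\gamma_i)\le0$. We pass to subsequences freely. With $e=f-H$, we have $\cA(\gamma_i)=\int_{\gamma_i}\lambda-e(y_i)+e(x_i)$. By \eqref{key},
\begin{equation}\label{time}
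\int_0^{T_i}\rho(\gamma_i(\tau))\,d\tau\le C\bigl(\rho(x_i)+\rho(y_i)\bigr).
\end{equation}

We first show that $\max_{\gamma_i}\rho\to0$. Reparametrize $\gamma_i$ to have velocity $X_G/\rho=X_\varphi+s_i\rho^{-2}X_\rho$. The new durations are bounded by \eqref{time}, so we may assume they tend to some $T\ge0$. The functions $\rho\circ\gamma_i$ have bounded derivatives $d\rho(X_\varphi)$, so we may assume they converge uniformly to a function $\rho_\infty$ on $[0,T]$. We also assume $x_i\to x$ and $y_i\to y$. Suppose $\rho_\infty\not\equiv0$.

If $T=0$, then $x=y$ lies in $V-S$, and the secants from $x_i$ to $y_i$ converge to the direction of $X_\varphi(x)$. By (R1), $X_\varphi(x)$ is $\omega$-orthogonal to the stratum of $L_{b_0}$ through $x$. That is, $d\varphi$ vanishes on this stratum at $x$, contradicting (i) for $V$.

If $T>0$, a diagonal subsequence converges on each component of $\{\rho_\infty>0\}$ to a trajectory of $X_\varphi$ in $V$. Each end of this trajectory is $x$, $y$ or a point of $S$, so its closure is a chord of $V$. The function $e$ vanishes on $S$, and $\lambda$ is positive on each $\gamma_i$. By Fatou's lemma, the sum of the actions of these limiting chords is at most $\liminf\cA(\gamma_i)\le0$. This contradicts (iii) for $V$.

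Thus $\max_{\gamma_i}\rho\to0$, and we return to the original parametrization. Along $\gamma_i$, the derivative of $\rho$ is $\rho\,d\rho(X_\varphi)=O(r^3)$, so $1/r$ has bounded derivative. Start from the end of $\gamma_i$ at which $r$ is larger. Then $r$ stays above half of its initial value for a time tending to infinity, unless the chord ends sooner. By \eqref{time}, the times $T_i$ are therefore bounded. Let $r_i$ and $u_i$ be the values of $r$ and $\varphi-t_i=s_i/r^2$ at $x_i$. Along $\gamma_i$, these two functions equal $r_i(1+o(1))$ and $u_i(1+o(1))$. We may assume that $\gamma_i$ shrinks to a point $q\in D$, that $\bn_i/r_i\to\nu$, and that $u_iT_i$ converges.

If $\lim u_iT_i>0$, we compute the action using $\lambda_S$. By \eqref{model} and (R2),
$$\cA(\gamma_i)=\int_{\gamma_i}\lambda_S+a(\pi y_i,y_i)-a(\pi x_i,x_i)\ge\bigl(\tfrac12u_iT_i-o(1)\bigr)r_i^2>0,$$
a contradiction.

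If $u_iT_i\to0$, the length of $\gamma_i$ is $O(r_i(r_i+u_i)T_i)=o(r_i)$. Then \eqref{limit} holds uniformly along $\gamma_i$, so the rescaled velocities converge uniformly to
$$v=\mu X_\varphi(q)+2(1-\mu)J\nu.$$
For $\xi\in T_qS_{b_0}$ we have $\omega(\xi,v)=\mu\,d\varphi(\xi)$. If $\mu>0$, then $q\in V$ and this is nonzero for some $\xi$. But then $v$ is a nonzero vector in the limiting direction of the secants, and (R1) fails. Hence $v=2J\nu$. Now (R3) applies, so $a(x_i,y_i)\ge c'r_i|y_i-x_i|$ for some $c'>0$ and all large $i$. The length of $\gamma_i$ is asymptotic to $|y_i-x_i|$, so Stokes' theorem gives
$$\cA(\gamma_i)=a(x_i,y_i)+O(|y_i-x_i|^2).$$
Since $|y_i-x_i|=o(r_i)$, this is positive for large $i$. The contradiction proves (iii), and with it the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{extend}]
We adapt McShane's extension formula \cite{M}. Rescale $X$ so that $\ell=1$, and let $\phi_T$ be its flow. The trajectories with ends on $Q$ and positive duration $T\le4\varepsilon$ form a compact set, and longer ones satisfy $e(y)-e(x)<T/2$. Hence there is a $\theta_0\in[\frac12,1)$ with $e(y)-e(x)\le\theta_0T$ for all of them. Extend $e$ continuously to $V$ with $|e|\le\varepsilon_0<\varepsilon$. For $j\ge1$ let
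$$e_j=\min\bigl(e+j\operatorname{dist}(\cdot,Q),\,\varepsilon_0\bigr),\qquad k_j(y)=\min_{T\ge0}\bigl(e_j(\phi_{-T}y)+\theta_0T\bigr).$$
The minimum is attained with $T\le4\varepsilon$, so $k_j$ is continuous. Clearly $|k_j|\le\varepsilon_0$, and $k_j(\phi_Ty)\le k_j(y)+\theta_0T$ for $T\ge0$.

The sequence $k_j$ is nondecreasing, and $k_j\le e$ on $Q$. For $y\in Q$, pass to a subsequence on which the minimizing times tend to some $T$, and let $x=\phi_{-T}y$. If $x\in Q$, then $\lim k_j(y)\ge e(x)+\theta_0T\ge e(y)$. Otherwise $\lim k_j(y)\ge\varepsilon_0\ge e(y)$. By Dini's theorem, $k_j\to e$ uniformly on $Q$.

To smooth $k_j$, fix a small $\eta>0$, approximate $k_j$ within $\eta^2$ by a smooth function, and average this along the flow over $[0,\eta]$. The average $k$ satisfies $dk(X)\le\theta_0+2\eta$, and it tends uniformly to $k_j$ as $\eta\to0$. Thus any $\theta\in(\theta_0,1)$ has the required property.
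\end{proof}

\end{document}
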